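\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ri}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fv}{\mathfrak v}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\bpm}{\begin{pmatrix}}
\newcommand{\epm}{\end{pmatrix}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Hodge Laplacian on Heisenberg and two-step groups]{Endpoint estimates for the Hodge Laplacian on the Heisenberg group, and failure of the $L^p$-theory on two-step groups}
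\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta_k$ be the Hodge Laplacian on $k$-forms for an arbitrary left-invariant Riemannian metric on the Heisenberg group $H_n$. We show that the following operators are of weak type $(1,1)$, bounded from $H^1$ to $L^1$, and bounded on $L^p$ for $1<p<\infty$:
\begin{itemize}
\item the spectral multipliers of $\Delta_k$ and of $d+d^*$ satisfying a Mihlin--H\"ormander condition of the optimal order $\rho>(2n+1)/2$;
\item the Riesz transforms $d\Delta_k^{-1/2}$ and the Hodge projections.
\end{itemize}
M\"uller, Peloso and Ricci had obtained the case $1<p<\infty$ for $U(n)$-invariant metrics.

We then show that these results do not extend to all groups of Heisenberg type. On certain two-step groups, for every left-invariant metric and every $p\ne2$, the Riesz transform on forms is unbounded on $L^p$ and the heat semigroup on forms is not uniformly bounded. This can happen as soon as $\dim[\fg,\fg]=2$, and it never happens on a nilpotent group with $\dim[\fg,\fg]\le1$.
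\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a complete Riemannian manifold, the Riesz transforms $\Ri_k=d\Delta_k^{-1/2}$ and the bounded functions of the Hodge Laplacian $\Delta_k$ are bounded on $L^2$ by spectral theory. Their behaviour on $L^p$ depends on the geometry at infinity, and it governs the Hodge decomposition of $L^p$-forms \cite{Str}. Much is known for $k=0$. The operator $\Ri_0$ is $L^p$-bounded, $1<p<\infty$, on every Lie group of polynomial growth \cite{A}, and it has recently been shown to be of weak type $(1,1)$ on every complete non-compact manifold \cite{CJLL}. For the sublaplacian on $H_n$, the Mihlin--H\"ormander theorem holds with any order larger than half the topological dimension \cite{He,MS}.

For forms of higher degree, general theorems such as those of \cite{Sik} assume Gaussian bounds on the heat kernel. These fail on $H_n$. In degrees $n$ and $n+1$ the heat kernel decays on the diagonal like $\tau^{-(n+1)/2}$, while the ball of radius $\sqrt\tau$ has volume about $\tau^{n+1}$ \cite{L,Sch}. Nevertheless M\"uller, Peloso and Ricci \cite{MPR1,MPR2} obtained, for $U(n)$-invariant metrics and $1<p<\infty$, the $L^p$-boundedness of all $\Ri_k$ and a multiplier theorem of order $\rho>(2n+1)/2$. They diagonalize $\Delta_k$ explicitly, which requires the $U(n)$-invariance. They then apply a two-parameter Marcinkiewicz theorem, which gives no information at $p=1$.
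\medskip

In this paper we remove both restrictions. Let $D=d+d^*$. For \emph{every} left-invariant metric on $H_n$ we prove the following (Theorem \ref{main} and Corollary \ref{riesz}).
\begin{enumerate}
\item[(a)] If $F$ satisfies a scale-invariant local $L^2$-Sobolev condition of order $\rho>(2n+1)/2$, then $F(D)$ and all $F(\Delta_k)$ are of weak type $(1,1)$, bounded from $H^1$ to $L^1$, and bounded on $L^p$ for $1<p<\infty$.
\item[(b)] The same bounds hold for the Riesz transforms, their adjoints and the Hodge projections, in every degree.
\end{enumerate}

In view of \cite{A}, one would like to have at least the $L^p$-bounds in (b), and a multiplier theorem of some order, on every nilpotent group. Our second main result disproves this, and locates the first failure in terms of the Lie algebra $\fg$ (Corollary \ref{products}, Theorem \ref{fail} and Proposition \ref{examples}).
\begin{enumerate}
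\item[(c)] If $\dim[\fg,\fg]\le1$, then for every left-invariant metric and $1<p<\infty$ the Riesz transforms are $L^p$-bounded and the heat semigroup on forms is uniformly $L^p$-bounded.
\item[(d)] On a certain two-step group with $\dim[\fg,\fg]=2$, both conclusions fail for every left-invariant metric and every $p\ne2$. So no Mihlin--H\"ormander theorem of any order holds there.
\item[(e)] The same failure occurs on a group of Heisenberg type of dimension $11$, and, already for $1$-forms, on a two-step group of dimension $7$.
\end{enumerate}

Some comments are in order.
\begin{itemize}
\item The order in (a) cannot be lowered, even for $k=0$. Indeed, by transplantation \cite{KST}, such a theorem implies the corresponding one on $\R^{2n+1}$.
\item Statements (d) and (e) concern the Riemannian Hodge projections. They do not conflict with decompositions built from homogeneous Laplacians on Rumin's complex, as in \cite{BR}.
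\item We do not classify the two-step groups on which the $L^p$-theory holds. Nor do we seek the optimal order for a fixed $p$, which for the sublaplacian is known in a partial range \cite{MNSS}.
\end{itemize}
\medskip

\noindent{\it Outline of the proofs.}
\medskip

In each Schr\"odinger representation $\pi_\la$, the de Rham complex splits into blocks of bounded dimension. For the standard metric this splitting is due to Schubert \cite{Sch}. We never compute the eigenvalues of the blocks. A homotopy formula bounds them from below, and a virial identity shows that they are monotone in $|\la|$, with a quantitative bound on the derivative (Section \ref{eigen}). This is enough for a weighted Plancherel estimate of the kind introduced by Hebisch \cite{He}.

Between degrees $n$ and $n+1$ the differential behaves at large scales like a second-order operator, as Rumin discovered \cite{R1}. Finite propagation speed then localizes the kernels at the wrong scale. We replace it by weighted resolvent bounds obtained from a Schur complement, and conclude with the interpolation argument of Mauceri and Meda \cite{MM} (Section \ref{kernels}).

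The counterexamples come from the one-dimensional representations. That the low spectrum on forms reflects the algebraic structure of $\fg$ is a theme of \cite{R2}. Here the point is that the rank of a certain map can drop along a \emph{curved} cone. The symbols of our operators then concentrate near that cone at low frequency, and Fefferman's argument for the ball multiplier \cite{F} applies.

\section{Differential forms and the Dirac operator on $H_n$}

Fix a left-invariant metric on $H_n$ and a central unit vector $T$. The bracket is a symplectic form on $T^\perp$. Hence $T^\perp$ has an orthonormal basis $X_1,\dots,X_{2n}$ whose only non-trivial commutators are
$$
[X_j,X_{n+j}]=a_jT,\qquad a_j>0,\quad 1\le j\le n .
$$
The metrics of \cite{MPR2} have all $a_j$ equal. Implicit constants may depend on $n$ and the $a_j$. In exponential coordinates $x=(z,t)\in\R^{2n}\times\R$,
$$
X_j=\partial_{z_j}-\tfrac{a_j}2z_{n+j}\partial_t,\qquad X_{n+j}=\partial_{z_{n+j}}+\tfrac{a_j}2z_j\partial_t,\qquad T=\partial_t .
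$$
The Riemannian distance $|x|$ from the identity satisfies
\begin{equation}\label{dist}
|x|\approx|z|+\min\big(|t|,|t|^{1/2}\big).
\end{equation}
So a ball of radius $r$ has volume comparable to $V(r)=r^{2n+1}(1+r)$, and the measure is doubling.

By means of the left-invariant coframe we regard forms as functions with values in the complexified exterior algebra $\Lambda=\bigoplus_k\Lambda^k$ of the dual of the Lie algebra. Let $\theta$ be dual to $T$. Let $e_i$ be exterior multiplication by the form dual to $X_i$, and let $\iota_i=e_i^*$. Every form is written as $\om=\alpha+\theta\wedge\beta$ with $\alpha,\beta$ \emph{horizontal}, i.e., not containing $\theta$. We identify $\om$ with the pair $(\alpha,\beta)$. On horizontal forms put
$$
d_H=\sum_ie_iX_i,\qquad \Omega=e(d\theta)=-\sum_ja_je_je_{n+j},\qquad L=-\sum_iX_i^2 .
$$
Then
\begin{equation}\label{d}
d=\bpm d_H&\Omega\\ T&-d_H\epm,\qquad d^*=\bpm d_H^*&-T\\ \Omega^*&-d_H^*\epm .
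\end{equation}
By Lefschetz's lemma, $\Omega$ is injective on horizontal forms of degree at most $n-1$, and it is bijective from degree $n-1$ to degree $n+1$.

The matrices $J_j=e_j\iota_{n+j}-e_{n+j}\iota_j$ are skew-adjoint, commute, and have eigenvalues $0,\pm i$. On a joint eigenvector of degree $k$, at most $k$ of them are non-zero. Set
$$
J=\sum_ja_jJ_j,\qquad \cL_j=-X_j^2-X_{n+j}^2-2a_jTJ_j .
$$
These operators act on $\alpha$ and $\beta$ separately.

\begin{lemma}\label{comm}
We have $\Delta_H:=d_Hd_H^*+d_H^*d_H=L-TJ$. The operators $\cL_j$ commute with each other and with $d_H,d_H^*,\Omega,\Omega^*,L,J$.
\end{lemma}

\begin{proof}
The anticommutation relations give $\Delta_H=L-\sum_{i,l}e_i\iota_l[X_i,X_l]=L-TJ$. Next,
$$
[-X_j^2-X_{n+j}^2,d_H]=2a_jT(e_jX_{n+j}-e_{n+j}X_j)=2a_jT[J_j,d_H],
$$
and $[J_j,\Omega]=0$. The remaining relations are obvious or follow by taking adjoints.
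\end{proof}

For $0\le k\le2n$ let $D_k$ act on $\Lambda^k\oplus\Lambda^{k+1}$-valued functions by
$$
D_k(\om,\om')=(d^*\om',d\om),
$$
and as zero in the other degrees. By completeness, $D$ and $D_k$ are essentially self-adjoint on test forms \cite{Ch}. We have $D=\sum_kD_k$, and the ranges of the summands are mutually orthogonal. Hence
\begin{equation}\label{sum}
F(D)=\sum_kF(D_k)\qquad\text{if }F(0)=0 .
\end{equation}
The Hodge star, with suitable signs, is a constant unitary matrix conjugating $D_k$ to $D_{2n-k}$. \emph{In Sections \ref{eigen} and \ref{kernels} we therefore assume $k\le n$.}

\section{Schr\"odinger representations and finite-dimensional blocks}

For $\la\ne0$ let $\pi_\la$ be the representation on $L^2(\R^n)$ with
$$
\pi_\la(X_j)=\sqrt{a_j|\la|}\,\partial_{u_j},\qquad \pi_\la(X_{n+j})=i\sgn(\la)\sqrt{a_j|\la|}\,u_j,\qquad\pi_\la(T)=i\la .
$$
A left-invariant operator on forms is written as $Af(x)=f*K(x)=\int K(y^{-1}x)f(y)\,dy$, with a matrix-valued kernel $K$. It corresponds to a family $\pi_\la(A)$ of operators on $L^2(\R^n)\otimes\Lambda$, and Plancherel's formula reads
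$$
\|K\|_2^2=c\int_\R\|\pi_\la(A)\|_{HS}^2\,|\la|^n\,d\la .
$$
When $\la$ is fixed we omit the symbol $\pi_\la$.

In the representation $\pi_\la$,
$$
\cL_j=a_j|\la|\big(-\partial_{u_j}^2+u_j^2-2i\sgn(\la)J_j\big).
$$
For $\nu\in\{-1,0,1,\dots\}^n$ let $E_\nu$ be the joint eigenspace on which $\cL_j=a_j|\la|(2\nu_j+1)$ for all $j$. We call it a \emph{block}. It depends on $\la$ only through $\sgn\la$. It is spanned by products of a joint eigenvector of the $J_j$ and a Hermite function whose index differs from $\nu$ by at most $1$ in each entry. Hence $\dim E_\nu\le\dim\Lambda$, and $L^2(\R^n)\otimes\Lambda=\bigoplus_\nu E_\nu$.

The blocks are compatible with the degree and with the splitting $(\alpha,\beta)$, and they are invariant under the operators of Lemma \ref{comm}. In particular $F(D_k)$ acts on each block as a function of a Hermitian matrix. Put $\lan\nu\ran=1+|\nu|$ and
$$
\kappa=\big(|\la|\lan\nu\ran\big)^{1/2}.
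$$
Then, on $E_\nu$,
\begin{equation}\label{kappa}
L\approx\kappa^2,\qquad\|d_H\|\lesssim\kappa .
\end{equation}
On horizontal forms of degree at most $n-1$ we have $\|J\|\le\sum_ja_j-\min_ja_j$, whereas $L\ge|\la|\sum_ja_j$. Lemma \ref{comm} therefore gives
\begin{equation}\label{DH}
\Delta_H\gtrsim\kappa^2\qquad\text{on horizontal elements of $E_\nu$ of degree}\le n-1 .
\end{equation}

We need smooth frequency cut-offs which commute with $d$. The operator $\cM=(\sum_j\cL_j)^2-T^2$ acts on $E_\nu$ as a scalar comparable to $\kappa^4$. Let $\chi\in C_c^\infty(\R)$ be real, equal to $1$ on $[0,C_0]$ and to $0$ on $[2C_0,\infty)$. The constant $C_0$ will be fixed after Lemma \ref{lower}. For $r>0$ set
$$
S_r=\chi(r^4\cM)\,\chi(-r^2T^2).
$$
This operator is scalar on each block, and $S_{r/2}S_r=S_r$.

\begin{lemma}\label{cutoff}
The kernel $s_r$ of $S_r$ satisfies, for every $N$,
$$
|s_r(x)|+r\sum_i|X_is_r(x)|+(r+r^2)|Ts_r(x)|\le \frac{C_N}{V(r)}\Big(1+\frac{|x|}r\Big)^{-N}.
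$$
\end{lemma}

\begin{proof}
In a basis diagonalizing $J$, the operator $\cM$ is diagonal with entries $(L+icT)^2-T^2$, $c\in\R$. These are positive, homogeneous of degree $4$, and injective in every non-trivial irreducible representation. Hulanicki's theorem \cite{Hu} says that Schwartz functions of such operators have Schwartz kernels. So $\chi(r^4\cM)$ has kernel $r^{-2n-2}\psi(z/r,t/r^2)$ with $\psi$ Schwartz.

Denote by a tilde the Fourier transform in $t$. Then
$$
s_r(z,t)=\frac1{V(r)}\psi_r\Big(\frac zr,\frac t{r+r^2}\Big),\qquad
\tilde\psi_r(z,\la)=\tilde\psi\Big(z,\frac{r\la}{1+r}\Big)\chi\Big(\frac{\la^2}{(1+r)^2}\Big).
$$
The numbers $r/(1+r)$ and $1/(1+r)$ are at most $1$, and one of them is at least $1/2$. Hence the $\psi_r$ form a bounded set of Schwartz functions. By \eqref{dist}, $|x|/r\lesssim1+|z|/r+|t|/(r+r^2)$, and the estimates follow.
\end{proof}

\section{First properties of the eigenvalues}\label{eigen}

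Fix a block, and let $\mu\ne0$ be an eigenvalue of $D_k$ on it. Then there are unit vectors $\om=(\alpha,\beta)$ of degree $k$ and $\om'=(\alpha',\beta')$ of degree $k+1$ with
\begin{equation}\label{eig}
d\om=\mu\om',\qquad d^*\om'=\mu\om,\qquad\text{and hence}\qquad d\om'=0,\quad d^*\om=0 .
\end{equation}

\begin{lemma}\label{lower}
We have $|\mu|\ge|\la|$. Moreover $|\mu|\gtrsim\kappa$ if $k<n$, and $|\mu|\gtrsim\min(\kappa,\kappa^2)$ if $k=n$.
\end{lemma}

\begin{proof}
Since $\om\perp\ker d$, every solution $\eta$ of $d\eta=\om'$ in the block satisfies $\|\eta\|\ge|\mu|^{-1}$. By \eqref{d}, the equation $d\om'=0$ means that
$$
\Omega\beta'=-d_H\alpha',\qquad T\alpha'=d_H\beta' .
$$
So $\eta=(i\la)^{-1}(\beta',0)$ is a solution, which proves the first bound.

For the others, consider $h=\bpm d_H^*&J\\0&-d_H^*\epm$. By Lemma \ref{comm},
$$
P:=dh+hd=\bpm L&Q\\0&L\epm,\qquad Q=[d_H,J]+[d_H^*,\Omega],
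$$
and $\|Q\|\lesssim\kappa$. The operator $P$ is invertible and commutes with $d$. Hence another solution is
$$
\eta=P^{-1}h\om'=\big(L^{-1}(d_H^*\alpha'+J\beta')+L^{-1}QL^{-1}d_H^*\beta',\ -L^{-1}d_H^*\beta'\big).
$$
By \eqref{kappa}, $\|\eta\|\lesssim\kappa^{-1}+\kappa^{-2}\|\beta'\|$. This settles the case $k=n$. If $k<n$, then $\Omega$ is injective in the degree $k$ of $\beta'$. So $\|\beta'\|\lesssim\|d_H\alpha'\|\lesssim\kappa$, and $\|\eta\|\lesssim\kappa^{-1}$.
\end{proof}

The same first argument shows that the complex is exact on every block, so that $D$ is injective on $L^2$.

To a frequency $R>0$ we attach the length
$$
r=r_k(R)=\begin{cases}R^{-1/2}&\text{if }k=n\text{ and }R<1,\\ R^{-1}&\text{otherwise.}\end{cases}
$$
By Lemma \ref{lower},
\begin{equation}\label{loc}
0<|\mu|\le4R\quad\Longrightarrow\quad|\la|\le4R\le4/r,\qquad\kappa\lesssim1/r .
\end{equation}
We fix $C_0$ so large that $S_r=1$ on every block containing such an eigenvalue.

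We now fix $\nu$ and $\sgn\la$, and let $|\la|$ vary. On $E_\nu$,
$$
d=d_0+|\la|^{1/2}d_1+|\la|d_2,
$$
where the three terms come from $\Omega$, $d_H$ and $T$, and the $d_i$ do not depend on $|\la|$. By Rellich's theorem \cite[Ch.~II, \S6]{K}, the eigenvalues and an orthonormal eigenbasis of $D_k$ can be chosen real-analytic in $|\la|\in(0,\infty)$. A branch $\mu(\la)$ which is not identically zero never vanishes, since $|\mu|\ge|\la|$ on a dense set.

\begin{lemma}\label{virial}
Along a non-zero branch,
$$
\la\frac{d\mu}{d\la}=\frac\sigma2\,\mu,\qquad\text{where }\ \sigma=\|\alpha\|^2+\|\beta'\|^2 .
$$
There are constants $0<c<C$ such that $\sigma\gtrsim\kappa^2$ if $c\le|\mu|\le C$, and $\sigma\gtrsim1$ otherwise.
\end{lemma}

\begin{proof}
Let $\cN(\alpha,\beta)=(0,\beta)$. Then $[\cN,d_i]=(i-1)d_i$, so that $\la\partial_\la d=\frac12(d+[\cN,d])$. First-order perturbation theory and \eqref{eig} give
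$$
\la\frac{d\mu}{d\la}=\operatorname{Re}\lan(\la\partial_\la d)\om,\om'\ran=\frac\mu2\big(1+\|\beta'\|^2-\|\beta\|^2\big)=\frac\sigma2\,\mu .
$$

Four of the components of \eqref{eig} read
\begin{align}
\Omega\beta&=\mu\alpha'-d_H\alpha,&\mu\beta&=\Omega^*\alpha'-d_H^*\beta',\label{e1}\\
d_H\beta&=i\la\alpha-\mu\beta',&d_H^*\beta&=\Omega^*\alpha .\label{e2}
\end{align}
If $\sigma>1/2$, both bounds hold, because $\kappa\lesssim1$ when $|\mu|\le C$. So assume $\sigma\le1/2$. Then $\|\beta\|^2\ge1/2$, and $\beta$ has degree $k-1\le n-1$.

The first equation in \eqref{e1} and Lemma \ref{lower} give $1\lesssim|\mu|+\kappa\lesssim|\mu|+|\mu|^{1/2}$. Hence $|\mu|\ge c$, and consequently $\kappa\lesssim|\mu|$. The second equation in \eqref{e1} now gives $|\mu|\lesssim1+|\mu|\sqrt\sigma$. Thus $\sigma\gtrsim1$ if $|\mu|>C$, with $C$ large. Finally, if $|\mu|\le C$, then $|\la|\le C$, and \eqref{DH} and \eqref{e2} give
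$$
\kappa^2\lesssim\|d_H\beta\|^2+\|d_H^*\beta\|^2\lesssim\sigma .\qedhere
$$
\end{proof}

\section{Weighted estimates for the kernels}\label{kernels}

In this section $R>0$ and $r=r_k(R)$. The function $F$ is bounded, Borel, and supported in $\{\frac14\le|s|\le4\}$, and $K$ is the kernel of $F(D_k/R)$. All constants are independent of $R$ and $F$. By the choice of $C_0$,
\begin{equation}\label{repro}
F(D_k/R)=F(D_k/R)S_r=S_rF(D_k/R).
\end{equation}

\subsection{A weighted Plancherel estimate}

\begin{prop}\label{planch}
For $0\le\gamma<1/2$,
$$
\Big\|\Big(1+\frac{|z|}{1+r}\Big)^\gamma K\Big\|_2\lesssim V(r)^{-1/2}\|F\|_2 .
$$
\end{prop}

\begin{proof}
Let $L'$ be the right-invariant sublaplacian. After a Fourier transform in $t$,
$$
L+L'=-2\sum_i\partial_{z_i}^2+\frac{\la^2}2\sum_ja_j^2(z_j^2+z_{n+j}^2)\gtrsim\la^2|z|^2 .
$$
By the L\"owner--Heinz inequality, $\||z|^\gamma K\|_2\lesssim\||T|^{-\gamma}(L+L')^{\gamma/2}K\|_2$.

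On the group Fourier transform, $L+L'$ acts by $B\mapsto\pi_\la(L)B+B\pi_\la(L)$. This map preserves $\operatorname{End}(E_\nu)$ and is $O(\kappa^2)$ there. The Fourier transform of $K$ is block diagonal, so
$$
\||z|^\gamma K\|_2^2\lesssim\sum_\nu\sum_\mu\int\big|F(\mu(\la)/R)\big|^2\lan\nu\ran^\gamma|\la|^{n+1-\gamma}\,\frac{d\la}{|\la|}.
$$
The inner sum runs over the boundedly many non-zero branches on $E_\nu$, for both signs of $\la$.

By Lemma \ref{virial}, $s=\mu(\la)/R$ is a monotone change of variable, with $|d\la/\la|=2\sigma^{-1}|ds/s|$. By \eqref{loc}, the integrand vanishes unless
$$
|\la|\lesssim\la_\nu:=\min\big(R,\ r^{-2}\lan\nu\ran^{-1}\big).
$$
On its support we have $|\la|^{n+1-\gamma}\sigma^{-1}\lesssim\la_\nu^{n+1-\gamma}$. This is clear where $\sigma\gtrsim1$. Elsewhere $R\approx r\approx1$ and $\sigma\gtrsim|\la|\lan\nu\ran$, so that the left side is $\lesssim|\la|^{n-\gamma}\lan\nu\ran^{-1}\lesssim\la_\nu^{n+1-\gamma}$. Therefore
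$$
\||z|^\gamma K\|_2^2\lesssim\|F\|_2^2\sum_\nu\lan\nu\ran^\gamma\la_\nu^{n+1-\gamma}.
$$

The series $\sum_\nu\lan\nu\ran^{2\gamma-n-1}$ converges because $\gamma<1/2$. So for $R\le1$ the last sum is $\lesssim r^{2\gamma-2n-2}$. For $R\ge1$ it is at most
$$
R^{n+1-\gamma}\sum_{\lan\nu\ran\le R}\lan\nu\ran^\gamma+R^{2n+2-2\gamma}\sum_{\lan\nu\ran>R}\lan\nu\ran^{2\gamma-n-1}\lesssim R^{2n+1}.
$$
In both cases the bound is $(1+r)^{2\gamma}/V(r)$. It remains to add the same estimate with $\gamma=0$.
\end{proof}

\subsection{Decay at the scale $r$}

Consider the bounded weights
$$
w(x)=\big(1+\eps\min(|x|/r,\,b)\big)^N,\qquad0<\eps\le1,\quad b>0,\quad N\in\mathbb N .
$$
We call a family of operators $Y=Y_R$ \emph{local} if it is uniformly bounded on $L^2$ and, for every $N$, there are $C_N$ and $\eps_N\in(0,1]$ such that
$$
\|wYw^{-1}-Y\|\le C_N\eps\qquad\text{for all }\eps\le\eps_N\text{ and all }b,R .
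$$
Sums and products of local families are local. If $Y$ is local and $Y^{-1}$ is uniformly bounded, then $Y^{-1}$ is local, by a Neumann series. Bounded constant matrices are local. So are convolutions with kernels bounded by the right-hand side of Lemma \ref{cutoff} for every $N$. This follows from Schur's test and the inequality
$$
|w(x)/w(y)-1|\le N\eps\,(1+|y^{-1}x|/r)^N .
$$

\begin{lemma}\label{resolvent}
There is a family of self-adjoint operators $A$ such that $F(D_k/R)=F(A)S_r$ and the resolvents $(A\pm i)^{-1}$ are local.
\end{lemma}

\begin{proof}
If $r=1/R$, take $A=D_k/R$. The weights $w^{\pm1}$ are bounded and Lipschitz, so they preserve the domain of $A$. The operator $wAw^{-1}-A$ is multiplication by a matrix of norm at most $R^{-1}|\nabla\log w|\le N\eps$. A Neumann series gives the claim.

Now let $k=n$, $R<1$ and $r=R^{-1/2}$. Group the components of $(\om,\om')$ as $(\beta,\alpha')$ and $(\alpha,\beta')$. By \eqref{d},
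$$
D_n=\bpm M&B\\B^*&Z\epm,\qquad M=\bpm0&\Omega^*\\\Omega&0\epm .
$$
Here $B$ has entries $0,d_H,-d_H^*$, and $Z$ has entries $0,\pm T$. The constant Hermitian matrix $M$ is invertible, because $\Omega$ is bijective from degree $n-1$ to degree $n+1$. Put $S=S_{r/2}$ and
$$
A=\frac1R\bpm M&BS\\B^*S&ZS\epm .
$$
This operator is bounded and self-adjoint. It agrees with $D_n/R$ on every block where $S_r\ne0$, so \eqref{repro} gives $F(D_n/R)=F(A)S_r$. With $\Theta=\operatorname{diag}(R^{1/2},1)$,
$$
Y:=\Theta(A\pm i)\Theta=\bpm M\pm iR&rBS\\ rB^*S&r^2ZS\pm i\epm ,
$$
and $Y$ is local by Lemma \ref{cutoff}.

The entry $M\pm iR$ has a uniformly bounded inverse. The inverse of its Schur complement is the lower right entry of $Y^{-1}$. This entry coincides with the lower right entry of $(A\pm i)^{-1}$, so it has norm at most $1$. By the block inversion formula, $Y^{-1}$ is uniformly bounded. Hence $Y^{-1}$ is local, and so is $(A\pm i)^{-1}=\Theta Y^{-1}\Theta$.
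\end{proof}

\begin{prop}\label{decay}
For every $N\in\mathbb N$,
$$
\big\|(1+|x|/r)^NK\big\|_2\lesssim V(r)^{-1/2}\|F\|_{L^2_{N+1}} .
$$
\end{prop}

\begin{proof}
The unitary operator $U=(A-i)(A+i)^{-1}$ and its inverse are local. Hence $\|wU^jw^{-1}\|\le(1+C_N\eps)^{|j|}$ for $j\in\mathbb Z$. Take $\eps=\eps_N/(1+|j|)$ and let $b\to\infty$. We obtain
$$
\big\|(1+|x|/r)^NU^jf\big\|_2\lesssim(1+|j|)^N\big\|(1+|x|/r)^Nf\big\|_2 .
$$
Since $F$ is supported in a fixed compact set, it has a Fourier expansion
$$
F(s)=\sum_jc_j\Big(\frac{s-i}{s+i}\Big)^j,\qquad\sum_j(1+|j|)^N|c_j|\lesssim\|F\|_{L^2_{N+1}} .
$$
By Lemma \ref{resolvent}, $K=\sum_jc_jU^js_r$, with $U$ acting on the columns of $s_r$. Lemma \ref{cutoff} completes the proof.
\end{proof}

\subsection{Estimates in $L^1$}

\begin{prop}\label{L1}
Let $\rho>(2n+1)/2$. There is $\delta>0$ such that, if $F$ is supported in $\{\frac12\le|s|\le2\}$, then
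\begin{align}
\int|K(x)|\,(1+|x|/r)^\delta\,dx&\lesssim\|F\|_{L^2_\rho},\label{size}\\
\int|K(y^{-1}x)-K(x)|\,dx&\lesssim\frac{|y|}r\,\|F\|_{L^2_\rho}.\label{smooth}
\end{align}
\end{prop}

\begin{proof}
Fix a smooth $\phi$ supported in $\{\frac14\le|s|\le4\}$ and equal to $1$ on $\{\frac12\le|s|\le2\}$. Apply Propositions \ref{planch} and \ref{decay} to the linear map sending $F$ to the kernel of $(\phi F)(D_k/R)$. Complex interpolation with parameter $\vartheta=\rho/(N+1)$ gives
$$
\Big\|\Big(1+\frac{|z|}{1+r}\Big)^{\gamma'}\Big(1+\frac{|x|}r\Big)^{\rho-\vartheta}K\Big\|_2\lesssim V(r)^{-1/2}\|F\|_{L^2_\rho},\qquad\gamma'=(1-\vartheta)\gamma .
$$
Since $\rho+\frac12>n+1$, we can choose $\gamma<1/2$, $N$ and $\delta>0$ so that $\rho'=\rho-\vartheta-\delta$ satisfies $\rho'+\gamma'>n+1$.

For $u=2^jr$, $j\ge0$, the ball $\{|x|\le u\}$ is contained in $\{|z|\lesssim u,\ |t|\lesssim u(1+u)\}$. Hence
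$$
\int_{|x|\le u}\Big(1+\frac{|z|}{1+r}\Big)^{-2\gamma'}dx\lesssim V(u)\Big(\frac{1+r}{1+u}\Big)^{2\gamma'}\le2^{j(2n+2-2\gamma')}V(r).
$$
Multiplying by $2^{-2j\rho'}$ and summing over $j$, we get
$$
\int\Big(1+\frac{|z|}{1+r}\Big)^{-2\gamma'}\Big(1+\frac{|x|}r\Big)^{-2\rho'}dx\lesssim V(r).
$$
Now \eqref{size} follows from the Cauchy--Schwarz inequality.

By \eqref{repro}, $XK=K*Xs_r$ for every left-invariant unit vector field $X$. Lemma \ref{cutoff} and \eqref{size} give $\|XK\|_1\lesssim r^{-1}\|F\|_{L^2_\rho}$. Integrating along a geodesic, we find $\int|K(xy)-K(x)|\,dx\lesssim r^{-1}|y|\,\|F\|_{L^2_\rho}$. This inequality, applied to the kernel $K(x^{-1})^*$ of $\bar F(D_k/R)$, is \eqref{smooth}.
\end{proof}

\section{$L^p$-multipliers and Riesz transforms}

\subsection{The multiplier theorem}

Fix an even smooth function $\eta$ supported in $\{\frac12\le|s|\le2\}$, with $\sum_{j\in\mathbb Z}\eta(2^{-j}s)=1$ for $s\ne0$. For $F$ continuous on $\R\setminus\{0\}$ put
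$$
\|F\|_{\rho,\mathrm{sloc}}=\sup_{R>0}\|\eta\,F(R\,\cdot)\|_{L^2_\rho}.
$$
We always set $F(0)=0$. This does not affect $F(D)$, since $D$ is injective. We denote by $H^1$ the space of forms whose components belong to the atomic Hardy space \cite{CW2} of the Riemannian distance.

\begin{thm}\label{main}
Let $H_n$ carry any left-invariant Riemannian metric, and let $\rho>(2n+1)/2$. If $\|F\|_{\rho,\mathrm{sloc}}<\infty$, then $F(D)$ and all $F(D_k)$, $0\le k\le2n$, are of weak type $(1,1)$, bounded from $H^1$ to $L^1$, and bounded on $L^p$ for $1<p<\infty$. Their norms are at most a constant times $\|F\|_{\rho,\mathrm{sloc}}$.
\end{thm}

\begin{proof}
By \eqref{sum} and Hodge duality it suffices to consider $F(D_k)$ with $k\le n$. Assume $\|F\|_{\rho,\mathrm{sloc}}=1$. Let $K_j$ be the kernel of $\eta(2^{-j}D_k)F(D_k)$, and let $r_j=r_k(2^j)$. By Proposition \ref{L1},
$$
\int_{|x|\ge2|y|}|K_j(y^{-1}x)-K_j(x)|\,dx\lesssim\min\big(|y|/r_j,\ (r_j/|y|)^\delta\big).
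$$
Since $r_j\ge\sqrt2\,r_{j+1}$, the sum over $j$ is bounded uniformly in $y$. So the partial sums $\sum_{|j|\le l}K_j$ satisfy H\"ormander's integral condition uniformly in $l$. The corresponding operators are uniformly bounded on $L^2$ and converge strongly to $F(D_k)$.

On a doubling metric measure space, an $L^2$-bounded operator whose kernel satisfies this condition is of weak type $(1,1)$, bounded from $H^1$ to $L^1$, and bounded on $L^p$ for $1<p\le2$ \cite{CW1,CW2}. These bounds pass to the limit. The range $p>2$ follows by applying the result to $\bar F$.
\end{proof}

\subsection{Applications}

\begin{cor}\label{riesz}
For every left-invariant metric on $H_n$ and every $k$, the three bounds of Theorem \ref{main} hold for $F(\Delta_k)$ if $\|F\|_{\rho,\mathrm{sloc}}<\infty$ for some $\rho>(2n+1)/2$. They also hold for $\Ri_k$, $\Ri_k^*$, and the orthogonal projections onto the closures of the exact and of the coexact forms.
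\end{cor}

\begin{proof}
We have $\Delta=D^2$, and the substitution $s\mapsto s^2$ preserves the condition on $F$. The operators $\Ri_k$ and $\Ri_k^*$ are the off-diagonal entries of $\sgn D_k$. The projections are the diagonal entries of $\mathbf 1_{\R\setminus\{0\}}(D_k)$.
\end{proof}

\begin{cor}\label{products}
Let $G$ be a simply connected nilpotent Lie group with $\dim[\fg,\fg]\le1$, endowed with any left-invariant metric, and let $1<p<\infty$. Then all $\Ri_k$ are bounded on $L^p$, and $\sup_{\tau>0}\|e^{-\tau\Delta_k}\|_{p\to p}<\infty$ for all $k$.
\end{cor}

\begin{proof}
The abelian case is classical. Otherwise, splitting off the radical of the bracket on $[\fg,\fg]^\perp$ shows that $G$ is a Riemannian product $H_n\times\R^m$. We may assume $m\ge1$. With primes referring to the two factors, $D=D'+\epsilon D''$ and $\Delta=\Delta'+\Delta''$, where $\epsilon$ is the parity of the degree in the first factor. The bound for $e^{-\tau\Delta}=e^{-\tau\Delta'}e^{-\tau\Delta''}$ follows from Corollary \ref{riesz}.

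Put $A=\log\Delta'-\log\Delta''$ and $\psi(u)=(1+e^{-u})^{-1/2}$. Then
$$
\sgn D=\sgn(D')\,\psi(A)+\epsilon\sgn(D'')\,\psi(-A).
$$
So it suffices to bound $\psi(\pm A)$, and we do this as in \cite{DV}. By Corollary \ref{riesz} and Mihlin's theorem, $e^{i\tau A}=\Delta'^{\,i\tau}\Delta''^{\,-i\tau}$ is a strongly continuous group of polynomial growth on $L^p$. Since $\psi'$ is a Schwartz function,
$$
\psi(\pm A)=c+\mathrm{p.v.}\int g(\tau)\,e^{\pm i\tau A}\,\frac{d\tau}\tau
$$
with $g$ Schwartz. The operator $\mathrm{p.v.}\int_{-1}^1e^{i\tau A}d\tau/\tau$ is $L^p$-bounded, by transference from the truncated Hilbert transform. What remains is an absolutely convergent integral.
\end{proof}

\section{Failure of the $L^p$-theory on two-step groups}

\subsection{A criterion}

Let $G$ be a simply connected two-step nilpotent Lie group. Let $\fv^*\subset\fg^*$ be the annihilator of $[\fg,\fg]$, and let $W\subset\Lambda^2\fv^*$ be the space of differentials of left-invariant $1$-forms. The pair $(\fv^*,W)$ determines $G$. Every non-zero subspace $W$ occurs, and $\dim W=\dim[\fg,\fg]$. For $k\ge1$ and $\xi\in\fv^*$ set
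$$
\ell_k(\xi)=\dim\big(\xi\wedge\Lambda^k\fv^*+W\wedge\Lambda^{k-1}\fv^*\big).
$$
We say that $G$ satisfies \emph{condition} $(\mathrm C_k)$ if there is an injective affine map $\jmath:\R^2\to\fv^*\setminus\{0\}$ such that
$$
\ell_k(\jmath(v))<\max_{\R^2}\,\ell_k\circ\jmath\qquad\text{whenever }|v|=1 .
$$

\begin{thm}\label{fail}
Assume $(\mathrm C_k)$, and let $1<p<\infty$, $p\ne2$. Then, for every left-invariant metric on $G$:
\begin{enumerate}
\item[(i)] neither $\Ri_k$ nor the Hodge projection $\Ri_k\Ri_k^*$ is bounded on $L^p$;
\item[(ii)] $\sup_{\tau>0}\|e^{-\tau\Delta_j}\|_{p\to p}=\infty$ for some $j$ with $1\le j\le k$.
\end{enumerate}
\end{thm}

The following examples are verified in the Appendix.

\begin{prop}\label{examples}
Condition $(\mathrm C_1)$ holds on a group of dimension $7$. Condition $(\mathrm C_2)$ holds on a group of dimension $9$ with $\dim[\fg,\fg]=2$. Condition $(\mathrm C_3)$ holds on a group of Heisenberg type of dimension $11$.
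\end{prop}

\subsection{Transference to the plane}

Fix a metric. Put $\fv=[\fg,\fg]^\perp$, and use exponential coordinates $(z,t)\in\fv\times[\fg,\fg]$. Let $\cN$ be the operator on $\Lambda$ which counts the factors belonging to $(\fv^*)^\perp$. Let $d_0$ be the differential on left-invariant forms; it lowers $\cN$ by one. On forms whose coefficients depend on $z$ only, $d$ is the constant coefficient operator with symbol
$$
d(\xi)=d_0+i\,e(\xi),\qquad\xi\in\fv^*,
$$
where $e(\xi)$ is exterior multiplication by $\xi$. Note that
\begin{equation}\label{scaling}
d(\eps\xi)=\eps\cdot\eps^{\cN}d(\xi)\,\eps^{-\cN}\qquad(\eps>0).
\end{equation}

For $\xi\ne0$ this complex is exact, as observed by Dixmier \cite{Dix}. Indeed, choose $X\in\fv$ with $\xi(X)=1$. The anticommutator of $d(\xi)$ with contraction by $X$ is $i$ plus a nilpotent matrix, hence invertible. So $D(\xi)=d(\xi)+d(\xi)^*$ is invertible, and the rank of $d(\xi)$ in each degree is constant for $\xi\ne0$.

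We write $M_p$ for the space of Fourier multipliers of $L^p(\R^2)$. It is a Banach algebra, it is closed under complex conjugation, and $M_p=M_{p'}$.

\begin{lemma}\label{transfer}
Let $A$ be a polynomial in the projections onto the $\Lambda^j$ and in operators $F(D)$, with $F$ bounded and continuous on $\R\setminus\{0\}$. Let $A(\xi)$ be the same expression in $D(\xi)$. Then the entries of $A(\eps\jmath(\cdot))$ have $M_p$-norm at most $C\|A\|_{p\to p}$, for all $\eps>0$.
\end{lemma}

\begin{proof}
Let $D^\flat$ and $A^\flat$ be the operators on $L^2(\fv)\otimes\Lambda$ with symbols $D(\xi)$ and $A(\xi)$. Fix $\psi\in C_c^\infty([\fg,\fg])$ with $\|\psi\|_2=1$. With $m=\dim[\fg,\fg]$, define isometries by
$$
I_bf(z,t)=b^{-m/2}\psi(t/b)f(z).
$$
We claim that
\begin{equation}\label{intertw}
AI_b-I_bA^\flat\to0\quad\text{strongly as }b\to\infty .
\end{equation}
This property is stable under sums, products and norm limits.

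The difference $D-D^\flat$ is a combination of $t$-derivatives with coefficients affine in $z$. So $\|DI_bf-I_bD^\flat f\|_2\to0$ for Schwartz $f$. Since $(D^\flat\pm i)^{-1}$ preserves the Schwartz space, \eqref{intertw} holds for $(D\pm i)^{-1}$. By the Stone--Weierstrass theorem it holds for $F(D)$ with $F\in C_0(\R)$.

For general $F$ it suffices to test on $f$ with $\hat f\in C_c^\infty(\fv^*\setminus\{0\})$. Then $f=\phi(D^\flat)f$ for some $\phi\in C_c(\R\setminus\{0\})$, and
$$
F(D)I_bf=(F\phi)(D)I_bf+o(1)=I_bF(D^\flat)f+o(1).
$$
This proves \eqref{intertw}. Consequently
$$
|\lan A^\flat f,g\ran|=\lim_{b\to\infty}|\lan AI_bf,I_bg\ran|\le\|A\|_{p\to p}\|\psi\|_p\|\psi\|_{p'}\|f\|_p\|g\|_{p'} .
$$
So $A(\xi)$ is an $L^p$-multiplier on $\fv^*$, and it is continuous away from $0$. By de Leeuw's theorem \cite{dL}, its restriction to an affine plane not containing $0$ is an $L^p$-multiplier with no larger norm.
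\end{proof}

\subsection{Multipliers which concentrate on a circle}

\begin{lemma}\label{kakeya}
Let $P_1,\dots,P_N$ be non-negative, non-zero polynomials on $\R^2$ without common zeros. Let $c_1<\dots<c_N$ and $b_1,\dots,b_N$ be real. Put
$$
\varphi_\eps=\frac{\sum_jb_j\eps^{c_j}P_j}{\sum_j\eps^{c_j}P_j},\qquad\varphi_0=\lim_{\eps\to0}\varphi_\eps ,
$$
so that $\varphi_0=b_1$ on a dense open set. If $\varphi_0(v)\ne b_1$ whenever $|v|=1$, then $\sup_{\eps>0}\|\varphi_\eps\|_{M_p}=\infty$ for $1<p<\infty$, $p\ne2$.
\end{lemma}

\begin{proof}
Write $P_j(\zeta)=(|\zeta|^2-1)^{l_j}Q_j(\zeta)$, with $Q_j$ not divisible by $|\zeta|^2-1$. Each $l_j$ is even, and there is a closed arc $\Gamma$ of the unit circle on which all $Q_j$ are positive.

For $a>0$ let $\Sigma(a)$ be the set of indices minimizing $c_j+al_j$. It has one element except for finitely many $a$. For small $a$ this element is $1$. For large $a$ it is the least $j$ with $l_j=0$, and for this index $b_j=\varphi_0|_\Gamma\ne b_1$. So there is an exceptional $a$ across which the value of $b_j$ changes. Fix this $a$, and let $\Sigma=\Sigma(a)$. For $v\in\Gamma$ and $v\cdot\zeta\ne0$,
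$$
\lim_{\eps\to0}\varphi_\eps(v+\eps^a\zeta)=\Phi_v(v\cdot\zeta),\qquad
\Phi_v(s)=\frac{\sum_{j\in\Sigma}b_jQ_j(v)(2s)^{l_j}}{\sum_{j\in\Sigma}Q_j(v)(2s)^{l_j}} .
$$
The function $\Phi_v$ is even and rational, without real poles. Its values at $0$ and $\infty$ are the $b_j$, $j\in\Sigma$, with smallest and largest $l_j$. These are different, by the choice of $a$.

Hence $\Phi_v-\Phi_v(\infty)$ is the Fourier transform of an even, non-zero function $k_v\in L^1(\R)$. This function is an exponential polynomial on $(0,\infty)$, and it is jointly continuous in $v$ and in its argument. Put $g_v(u)=\int_0^1k_v(u-y)\,dy$. If $g_v$ vanished on $[2,3]$, then by analyticity $k_v$ would be periodic on $(0,\infty)$, hence zero. By compactness,
\begin{equation}\label{reach}
\int_2^3|g_v(u)|^p\,du\ge c>0\qquad(v\in\Gamma).
\end{equation}

We now follow \cite{F}, where the next step is attributed to Y.~Meyer. Suppose that $\|\varphi_\eps\|_{M_p}\le C$; we may assume $p<2$. Let $T_v$ be the operator with multiplier $\Phi_v(v\cdot\zeta)$. Apply the $\ell^2$-valued extension of the multiplier $\varphi_\eps(\eps^a\,\cdot)$ to the functions $e^{i\eps^{-a}v_l\cdot x}f_l(x)$, where $v_l\in\Gamma$ and $f_l\in L^2\cap L^p$. Letting $\eps\to0$, dominated convergence in $L^2$ and Fatou's lemma give
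\begin{equation}\label{meyer}
\Big\|\Big(\sum_l|T_{v_l}f_l|^2\Big)^{1/2}\Big\|_p\le C\Big\|\Big(\sum_l|f_l|^2\Big)^{1/2}\Big\|_p .
\end{equation}

Besicovitch's construction \cite[Ch.~X, \S1]{St} provides, for every $\delta>0$, finitely many congruent rectangles $B_l$ with the following properties. Each $B_l$ has a side of length $1$ in a direction $v_l$, the translates $B_l+2v_l$ are disjoint, and $|\bigcup B_l|\le\delta\sum|B_l|$. After keeping a fixed proportion of them and rotating, we may assume that $v_l\in\Gamma$.

Take $f_l=\mathbf 1_{B_l}$. On $B_l+2v_l$ we have $T_{v_l}f_l=g_{v_l}(u)$, where $u\in[2,3]$ is the coordinate along $v_l$. By \eqref{reach}, the $p$-th power of the left side of \eqref{meyer} is at least $c\sum|B_l|$. By H\"older's inequality, that of the right side is at most $C^p\delta^{1-p/2}\sum|B_l|$. For small $\delta$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{fail}}

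Here $d(\xi)$ is regarded as a matrix from $\Lambda^k$ to $\Lambda^{k+1}$, in orthonormal bases of eigenvectors of $\cN$. If $I$ is a set of basis vectors, $\cN(I)$ is the sum of their eigenvalues. We denote by $d_{I,I'}(\xi)$ the minor with rows $I$ and columns $I'$. We use twice the fact that the rank of a matrix of polynomials on $\R^2$ attains its maximum on a dense open set. When Lemma \ref{kakeya} is applied, the polynomials vanishing identically on $\jmath(\R^2)$ are discarded.

\smallskip
(i) Suppose that $\Ri_k$ or $\Ri_k\Ri_k^*$ is $L^p$-bounded. The symbol of $\Ri_k\Ri_k^*$ is the orthogonal projection $\Pi(\xi)$ onto the range $E(\xi)$ of $d(\xi)$. Since $\Ri_k$ is an entry of $\sgn D$, Lemma \ref{transfer} shows in either case that the functions
$$
\varphi_\eps(\zeta)=\tr\big(\cN\,\Pi(\eps\jmath(\zeta))\big)
$$
are bounded in $M_p$.

Let $q=\dim E(\xi)$, which is constant for $\xi\ne0$. If a $q$-dimensional subspace has Pl\"ucker coordinates $(y_I)$ and orthogonal projection $\Pi$, then
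$$
\tr(\cN\Pi)=\sum_I\cN(I)|y_I|^2\Big/\sum_I|y_I|^2 .
$$
For each $I'$ with $|I'|=q$, the vector $(d_{I,I'}(\xi))_I$ is a multiple of the Pl\"ucker vector of $E(\xi)$. Moreover $E(\eps\xi)=\eps^\cN E(\xi)$, by \eqref{scaling}. Therefore
$$
\tr\big(\cN\,\Pi(\eps\xi)\big)=\frac{\sum_jj\,\eps^{2j}P_j(\xi)}{\sum_j\eps^{2j}P_j(\xi)},\qquad P_j=\sum_{\substack{|I|=|I'|=q\\ \cN(I)=j}}|d_{I,I'}|^2 .
$$
The $P_j$ have no common zero in $\fv^*\setminus\{0\}$.

As $\eps\to0$, the space $\eps^\cN E(\xi)$ tends to the graded space associated with the filtration $E(\xi)\cap\{\cN\ge l\}$. Hence the trace tends to
$$
\sum_{l\ge1}\dim\big(E(\xi)\cap\{\cN\ge l\}\big)=\sum_{l\ge1}\Big(q-\rank\big(\mathbf 1_{\{\cN<l\}}\,d(\xi)\big)\Big).
$$
For $l=1$ the rank is $\ell_k(\xi)$. By $(\mathrm C_k)$, the value of $\varphi_0$ at each point of the unit circle is strictly larger than its generic value. This contradicts Lemma \ref{kakeya}.

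\smallskip
(ii) The semigroup $e^{-\tau\Delta_0}$ is contractive on $L^p$. Suppose that $e^{-\tau\Delta_j}$ is uniformly $L^p$-bounded for $1\le j\le k$ as well. Then so are the resolvents $(1+\tau\Delta_j)^{-1}$, $0\le j\le k$. The non-zero eigenvalues of $d^*d$ in degree $j$ and of $dd^*$ in degree $j+1$ coincide. Hence
$$
f_\tau(\xi):=\tr\frac{\tau\,d(\xi)^*d(\xi)}{1+\tau\,d(\xi)^*d(\xi)}=\sum_{j=0}^k(-1)^{k-j}\tr\frac{\tau\Delta_j(\xi)}{1+\tau\Delta_j(\xi)} .
$$
By Lemma \ref{transfer}, the functions $\varphi_\eps(\zeta)=f_\tau(\eps\jmath(\zeta))$, with $\tau=\eps^{-\sqrt5}$, are bounded in $M_p$.

By the Cauchy--Binet formula and \eqref{scaling},
$$
\det\big(1+\tau\,d(\eps\xi)^*d(\eps\xi)\big)=\sum_{i,j}\tau^j\eps^{2i}P_{ij}(\xi).
$$
Here $P_{ij}$ is the sum of $|d_{I,I'}|^2$ over $|I|=|I'|=j$ with $j+\cN(I)-\cN(I')=i$, and $P_{00}=1$. Now $f_\tau$ is obtained by applying $\tau\partial_\tau\log$ to the determinant. So $\varphi_\eps$ has the form required in Lemma \ref{kakeya}, with the distinct exponents $2i-\sqrt5\,j$ and the coefficients $j$.

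It remains to compute $\varphi_0$. Let $B(\xi)$ be the compression of $e(\xi)$ to a map from $\ker d_0\subset\Lambda^k$ to $(d_0\Lambda^k)^\perp\subset\Lambda^{k+1}$. Row and column operations by matrices $1+O(\eps)$ bring $d(\eps\xi)$ to the block diagonal form
$$
\operatorname{diag}\big(d_0+O(\eps),\ i\eps B(\xi)+O(\eps^2)\big),
$$
where the first block is invertible. So $\rank d_0+\rank B(\xi)$ singular values are $\gtrsim\eps$, and the others are $O(\eps^2)$. Since $2<\sqrt5<4$,
$$
\varphi_0(\zeta)=\rank d_0+\rank B(\jmath(\zeta)).
$$
The map $B(\xi)$ commutes with $\cN$, and on $\{\cN=0\}$ it has rank $\ell_k(\xi)-\dim(W\wedge\Lambda^{k-1}\fv^*)$. By $(\mathrm C_k)$, the value of $\varphi_0$ at each point of the unit circle is strictly smaller than its generic value. This again contradicts Lemma \ref{kakeya}.\qed

\section{Appendix}

We prove Proposition \ref{examples} by giving $\fv^*$, $W$ and $\jmath$ in each case.

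\subsection{Dimension $7$}

Let $\fv^*$ have the basis $x_1,x_2,y_1,y_2$, and let $W$ be spanned by
$$
x_1\wedge x_2,\qquad y_1\wedge y_2,\qquad x_1\wedge y_2+y_1\wedge x_2 .
$$
A combination with coefficients $A,B,C$ is decomposable if and only if $AB=C^2$. It is then a multiple of $(sx_1+ty_1)\wedge(sx_2+ty_2)$ for some real $s,t$.

Let $\xi=c_1x_1+c_2x_2+c_3y_1+c_4y_2\ne0$. The spaces $\xi\wedge\fv^*$ and $W$ have dimension $3$. They intersect non-trivially if and only if $\xi$ lies in the span of such a pair $sx_1+ty_1$, $sx_2+ty_2$. This means that $c_1c_4=c_2c_3$. So $\ell_1(\xi)<6$ on this cone, and $\ell_1(\xi)=6$ off it. Condition $(\mathrm C_1)$ holds with
$$
(c_1,c_2,c_3,c_4)=(1+\zeta_1,\ \zeta_2,\ \zeta_2,\ 1-\zeta_1).
$$

\subsection{Two-dimensional commutator}

Let $\fv^*$ have the basis $x_1,x_2,x_3$, $y_0,\dots,y_3$, and let $W$ be spanned by
$$
\om_1=\sum_{i=1}^3x_i\wedge y_{i-1},\qquad\om_2=\sum_{i=1}^3x_i\wedge y_i .
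$$
Let $\xi=\sum c_ix_i\ne0$. Then $\ell_2(\xi)$ is $15$ plus the rank of the map
$$
(a,b)\mapsto\om_1\wedge a+\om_2\wedge b,\qquad(\fv^*/\xi)^2\to\Lambda^3(\fv^*/\xi).
$$
This rank is the sum of two ranks, one for $a,b$ in the span of the $x_i$ and one for $a,b$ in the span of the $y_i$. Both are generically maximal on any affine plane of such $\xi$, so it suffices to show that the first one drops.

The kernel of the first map is given by the equations
$$
x_1\wedge a=0,\quad x_2\wedge a+x_1\wedge b=0,\quad x_3\wedge a+x_2\wedge b=0,\quad x_3\wedge b=0\pmod\xi .
$$
Modulo $\xi$, the forms $x_2\wedge x_3$, $x_3\wedge x_1$, $x_1\wedge x_2$ are $c_1,c_2,c_3$ times a fixed non-zero form. Suppose that $\xi$ is not a multiple of $x_1$ or $x_3$. Then the outer equations give $a=sx_1$ and $b=tx_3$, and the inner ones become $sc_3+tc_2=sc_2+tc_1=0$. So the kernel is non-trivial exactly when $c_1c_3=c_2^2$. By semicontinuity it is also non-trivial in the two excluded directions, which lie on this cone. Condition $(\mathrm C_2)$ holds with
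$$
(c_1,c_2,c_3)=(1+\zeta_1,\ \zeta_2,\ 1-\zeta_1).
$$

\subsection{A group of Heisenberg type}

Let $\fv^*=\mathbb H\oplus\mathbb H$, where $\mathbb H$ denotes the quaternions, and identify this space with its dual. Let $I_1,I_2,I_3$ be the maps $(u,u')\mapsto(qu,-qu')$ for $q=i,j,k$. They are anticommuting orthogonal complex structures. So the forms $\om_l=\lan I_l\,\cdot,\cdot\ran$ span the space $W$ of a group of Heisenberg type of dimension $11$. Note that $I_1I_2I_3(u,u')=(-u,u')$. We claim that, for $\xi=(u,u')\ne0$,
$$
\xi\wedge\Lambda^3\fv^*+W\wedge\Lambda^2\fv^*=\Lambda^4\fv^*\quad\Longleftrightarrow\quad|u|\ne|u'| .
$$
This gives $(\mathrm C_3)$ with $\jmath(\zeta)=(1,\zeta)$, $\zeta\in\C\subset\mathbb H$.

If $|u|=|u'|$, write $u'=-ug$ with $|g|=1$. Then $\xi$ and all the $\om_l$ restrict to zero on the four-dimensional subspace $\{(y,yg):y\in\mathbb H\}$. So the sum is not all of $\Lambda^4\fv^*$.

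Conversely, let $\beta\in\Lambda^4\fv^*$ be orthogonal to the sum. With $\iota(\xi)=e(\xi)^*$, this means that $\iota(\xi)\beta=0$ and $e(\om_l)^*\beta=0$. The commutator $[e(\om_l)^*,e(\om_l)]$ vanishes in the middle degree, so $e(\om_l)\beta=0$ as well. For every $\eta\in\fv^*$,
$$
[\iota(\eta),e(\om_l)]=e(I_l\eta),\qquad[e(\om_l)^*,e(\eta)]=\iota(I_l\eta).
$$
These identities give, in turn,
$$
e(I_3\xi)\beta=0,\qquad\iota(I_2I_3\xi)\beta=0,\qquad e(I_1I_2I_3\xi)\beta=0 .
$$
The anticommutator of $\iota(\xi)$ and $e(I_1I_2I_3\xi)$ is the scalar $|u'|^2-|u|^2$, and it annihilates $\beta$. So $\beta=0$ if $|u|\ne|u'|$.\qed

\begin{thebibliography}{MNSS}

\bibitem[A]{A} G. Alexopoulos, \emph{An application of homogenization theory to harmonic analysis: Harnack inequalities and Riesz transforms on Lie groups of polynomial growth}, Canad. J. Math. 44 (1992), 691--727.

\bibitem[BR]{BR} A. Baldi, A. Rosa, \emph{$L^p$-Hodge decomposition and global integral estimates on the Cartan group}, arXiv:2604.15206.

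\bibitem[CJLL]{CJLL} R. Chen, R. Jiang, B. Li, H.-Q. Li, \emph{The Coulhon--Duong conjecture for the Riesz transform on complete Riemannian manifolds}, arXiv:2609.23503.

\bibitem[Ch]{Ch} P. Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. 12 (1973), 401--414.

\bibitem[CW1]{CW1} R. Coifman, G. Weiss, \emph{Analyse harmonique non-commutative sur certains espaces homog\`enes}, Lecture Notes in Math. 242, Springer, 1971.

\bibitem[CW2]{CW2} R. Coifman, G. Weiss, \emph{Extensions of Hardy spaces and their use in analysis}, Bull. Amer. Math. Soc. 83 (1977), 569--645.

\bibitem[dL]{dL} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. 81 (1965), 364--379.

\bibitem[Di]{Dix} J. Dixmier, \emph{Cohomologie des alg\`ebres de Lie nilpotentes}, Acta Sci. Math. Szeged 16 (1955), 246--250.

\bibitem[DV]{DV} G. Dore, A. Venni, \emph{On the closedness of the sum of two closed operators}, Math. Z. 196 (1987), 189--201.

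\bibitem[F]{F} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem[He]{He} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. 65 (1993), 231--239.

\bibitem[Hu]{Hu} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. 78 (1984), 253--266.

\bibitem[K]{K} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1976.

\bibitem[KST]{KST} C. Kenig, R. Stanton, P. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. 46 (1982), 28--44.

\bibitem[L]{L} J. Lott, \emph{Heat kernels on covering spaces and topological invariants}, J. Differential Geom. 35 (1992), 471--510.

\bibitem[MM]{MM} G. Mauceri, S. Meda, \emph{Vector-valued multipliers on stratified groups}, Rev. Mat. Iberoamericana 6 (1990), 141--154.

\bibitem[MNSS]{MNSS} D. M\"uller, L. Niedorf, A. Seeger, B. Stovall, \emph{Bochner--Riesz means on the Heisenberg group}, arXiv:2607.02189.

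\bibitem[MPR1]{MPR1} D. M\"uller, M. M. Peloso, F. Ricci, \emph{$L^p$-spectral multipliers for the Hodge Laplacian acting on $1$-forms on the Heisenberg group}, Geom. Funct. Anal. 17 (2007), 852--886.

\bibitem[MPR2]{MPR2} D. M\"uller, M. M. Peloso, F. Ricci, \emph{Analysis of the Hodge Laplacian on the Heisenberg group}, Mem. Amer. Math. Soc. 233 (2015), no. 1095; arXiv:1206.4540.

\bibitem[MS]{MS} D. M\"uller, E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. 73 (1994), 413--440.

\bibitem[R1]{R1} M. Rumin, \emph{Formes diff\'erentielles sur les vari\'et\'es de contact}, J. Differential Geom. 39 (1994), 281--330.

\bibitem[R2]{R2} M. Rumin, \emph{Around heat decay on forms and relations of nilpotent Lie groups}, arXiv:math/0112057.

\bibitem[Sch]{Sch} L. Schubert, \emph{The Laplacian on $p$-forms on the Heisenberg group}, arXiv:math/9807148.

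\bibitem[Sik]{Sik} A. Sikora, \emph{Riesz transform, Gaussian bounds and the method of wave equation}, Math. Z. 247 (2004), 643--662.

\bibitem[St]{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem[Str]{Str} R. Strichartz, \emph{Analysis of the Laplacian on the complete Riemannian manifold}, J. Funct. Anal. 52 (1983), 48--79.

\end{thebibliography}

\end{document}
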